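\documentclass[12pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Hilb}{\operatorname{Hilb}}
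\newcommand{\Mob}{\operatorname{Mob}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Finiteness of saturated b-divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the saturated mobile b-divisors of a weak log Fano
contraction are sums of finitely many of them. Hence they are all
free on one resolution, and Shokurov's Canonical Confinement
Conjecture holds in every dimension.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

We prove a finiteness theorem for the linear systems which are
saturated in the sense of Shokurov. The ground field is algebraically
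closed, of characteristic zero.

\begin{thm}\label{M}
Let $X\to S$ be a contraction onto an affine variety. Let $(X,B)$ be a
Kawamata log terminal log pair, with $B$ not necessarily effective,
such that $-(K+B)$ is nef/$S$ and big/$S$. Let $\mathfrak M$ be the set
of b-free/$S$ b-divisors $\bM$ of $X$ which are saturated, that is
$$
H^0(X,\lceil \bM+\bA(X,B)\rceil)=H^0(X,\bM).
$$
Then there exist $\bN_1,\ldots,\bN_p\in\mathfrak M$ such that every
$\bM\in\mathfrak M$ has the form
$$
a_1\bN_1+\cdots+a_p\bN_p\qquad (a_j\in\Z_{\ge 0}),
$$
up to linear equivalence and pullbacks of Cartier divisors on $S$.
\end{thm}

For $X=S$, this describes the ideals which coincide with their own
multiplier ideal: up to an invertible factor and integral closure, they
are products of finitely many fixed ideals.

Shokurov's inductive approach to flips~\cite{Sh} rests on two
conjectures about weak log Fano contractions. The FGA Conjecture
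(\cite{Sh}, Conjecture 4.39) asserts that bounded asymptotically
saturated algebras are finitely generated. The Canonical Confinement
Conjecture (\cite{Sh}, Conjecture 6.14), which implies it, concerns
individual linear systems. In the form recalled in~\cite{Bi}, Section 6,
it predicts a constant $c>0$ and a bounded family of crepant terminal
models $(Y,B_Y)$ such that every $\bM\in\mathfrak M$ has, on one of
these models, a member $D$ with $(Y,B_Y+cD)$ canonical.

Shokurov proved both conjectures in dimension at most two (see also the
chapters by Corti--McKernan--Takagi and by McKernan in~\cite{Co}). Flips
were later constructed without them, using special features of
restricted adjoint algebras~\cite{HM,BCHM}. Ambro proved the FGA
Conjecture for torus invariant algebras~\cite{A3} and, by means of his
semiampleness criterion, for algebras whose mobile b-divisors all
descend to one model~\cite{A1}. As far as we know, canonical confinement
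was open in every dimension greater than two. Theorem~\ref{M} gives more
than was conjectured: one model suffices, and no base points remain.

\begin{thm}\label{CCS}
In the setting of Theorem~\ref{M}, there exist a resolution $Y\to X$,
with crepant boundary $B_Y$, and $c>0$, such that every
$\bM\in\mathfrak M$ satisfies:
\begin{itemize}
\item[(1)] $\bM=\overline{\bM_Y}$, and $\vert\bM_Y\vert$ is base point free.
\item[(2)] $(Y,B_Y+cD)$ is terminal for general $D\in\vert\bM_Y\vert$.
\end{itemize}
\end{thm}

Not every terminal model will do. For example, the anticanonical pencil
of a del Pezzo surface of degree one is saturated and has a base point.

Thus the one-model hypothesis of~\cite{A1} holds automatically, after
truncation, on a weak log Fano contraction. We obtain the FGA Conjecture
as a consequence, together with the finiteness of the resulting models,
whose toric case is in~\cite{A3}.

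\begin{thm}\label{FGA}
In the setting of Theorem~\ref{M}, every bounded functional algebra
$\cL$ of $X/S$ which is asymptotically saturated with respect to $(X,B)$
is finitely generated. As $\cL$ varies, the normalizations $\bar\cL$
define only finitely many rational maps $X\dashrightarrow\Proj\bar\cL$,
up to isomorphism.
\end{thm}

To prove Theorem~\ref{M}, we suppose that there are infinitely many
indecomposable $\bM_i\in\mathfrak M$. After the preliminaries of Section
1, we show in Section 2 that saturated linear systems do not move in
families, so the size $r_i$ of $\bM_i$ tends to infinity. In Sections 3
and 4 we find a fibration, independent of $i$, on whose base $\bM_i/r_i$
can be approximated by fixed linear systems. In Section 5 we deduce that
$\bM_i/r_i$ converges, in a strong sense, to a semiample real divisor.
In Section 6 this allows us to split a summand off $\bM_i$.

Several of the tools are borrowed. Section 3 starts from the
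differentiation method of Ein--K\"uchle--Lazarsfeld and
Nakamaye~\cite{EKL,Na}, in the form given by Ambro--Ito~\cite{AI}. That
a gap in local positivity yields a fibration is an idea of Nakamaye and
Hwang--Keum~\cite{HK}, and degree estimates like ours appear
in~\cite{Ba}. Section 4 is modelled on Demailly's approximation by
multiplier ideals~\cite{De}. In Section 5 we read saturation as a
condition on lattice points, as in~\cite{A3}, and use the compactness of
valuations of bounded log discrepancy, as in~\cite{JM}. The last step is
a division theorem of Skoda type (cf.~\cite{La}, Section 9.6).

\section{Preliminary}

\subsection{Saturation}

We use the terminology of~\cite{A1}, Section 1, for b-divisors and log
pairs. Throughout, $S=\Spec R$ and $n=\dim X$, and the words free, nef,
big and ample are understood over $S$. An $\R$-Cartier divisor on a
model of $X$, or on the base of a fibration of a model, is identified
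with the b-divisor that it defines by pullback. The \emph{mobile
b-divisor} of a non-zero finitely generated $R$-module $V\subset k(X)$
is $\Mob V=\max\{-(g);\ 0\ne g\in V\}$. These are exactly the b-free
b-divisors. By the Negativity Lemma, a b-nef b-divisor is at most the
Cartier closure of its trace on any $\Q$-factorial model.

We regard b-divisors as homogeneous functions on the valuations
$v=t\cdot\mult_E$, where $t>0$ and $E$ is a prime b-divisor of $X$. The
log discrepancy function of a Kawamata log terminal pair $(X,B)$ is
$$
A(t\cdot\mult_E)=t(1+\mult_E\bA(X,B))>0.
$$
An inequality between such functions, strict or not, is required at
every $v$. It holds \emph{over} a subset $U$ of a base if it holds
whenever the generic point of the center of $v$ on that base lies in
$U$. Set $\cJ(\bD)=\cO_X(\lceil\bD+\bA(X,B)\rceil)$. Its module of
global sections is
$$
J(\bD)=\{g\in k(X)^\times;\ (g)+\bD+A>0\}\cup\{0\}.
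$$
If $\bD$ is $\R$-b-Cartier, $\cJ(\bD)$ is computed on any log resolution
to which $\bD$ descends. From now on, \emph{saturated} means b-free with
$J(\bM)=H^0(\bM)$. Equivalently, every b-free $\bN<\bM+A$ satisfies
$\bN\le\bM$.

A b-divisor is \emph{trivial} if it is linearly equivalent to the
pullback of a Cartier divisor on $S$. Two b-divisors are
\emph{equivalent} if their difference is trivial. A non-trivial b-free
b-divisor is \emph{indecomposable} if it is not the sum of two
non-trivial b-free b-divisors.

\begin{lem}\label{basic}
Let $\bM$ be saturated.
\begin{itemize}
\item[(1)] $J(\bM-\bN)=H^0(\bM-\bN)$ for every b-free $\bN$. In
particular, $J(0)=R$.
\item[(2)] If $q$ is a positive integer and $H^0(\bM/q)\ne0$, then
$\Mob H^0(\bM/q)$ is saturated.
\item[(3)] $\bM$ is equivalent to a finite sum of indecomposable
saturated b-divisors.
\end{itemize}
\end{lem}

\begin{proof}
(1) If $0\ne g\in J(\bM-\bN)$, then $gH^0(\bN)\subseteq J(\bM)=H^0(\bM)$.
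Hence $(g)+\bM\ge\bN$.

(2) Let $\bN=\Mob H^0(\bM/q)$ and $\bN'=\Mob J(\bN)$, so that
$\bN'<\bN+A$. Saturation and induction on $a$ give
$a\bN'+(q-a)\bN\le\bM$ for $0\le a\le q$. Therefore
$J(\bN)\subseteq H^0(\bM/q)=H^0(\bN)$.

(3) Let $\bM$ descend to a resolution $Y$, projective over $S$. In a
decomposition of $\bM$ into b-free summands, each summand is saturated
by (1), and descends to $Y$ by negativity. A free divisor which is
numerically trivial is trivial. Some linear form on $N^1(Y/S)$ is at
least $1$ on all non-zero integral nef classes, so the number of
non-trivial summands is bounded.
\end{proof}

\subsection{Fano pairs}

By a \emph{Fano pair} $(X/S,B)$ we mean a projective contraction
$X\to S$, with $X$ nonsingular, and a $\Q$-divisor $B$ with simple
normal crossings support and coefficients in $(-\infty,1)$, such that
$$
H=-(K+B)
$$
is ample. Saturation is preserved by crepant pullback, and by increasing
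$B$ as long as the pair stays Kawamata log terminal. By Kodaira's Lemma,
every model of a pair as in Theorem~\ref{M} is dominated by a Fano pair
whose boundary is at least the crepant one. We refer to this replacement
as \emph{passing to a higher model}. By Lemma~\ref{basic}(3),
Theorem~\ref{M} follows from the next statement.
\begin{itemize}
\item[$(F_n)$] A Fano pair of dimension $n$ has only finitely many
indecomposable saturated b-divisors, up to equivalence.
\end{itemize}

\begin{lem}\label{field}
If $(F_n)$ holds over uncountable algebraically closed fields, it holds
for geometrically irreducible $X$ over every field $k$ of characteristic
zero.
\end{lem}

\begin{proof}
Let $k'\supset k$ be uncountable and algebraically closed. By flat base
change, a b-Cartier b-divisor is trivial, b-free or saturated over $k$
if and only if it is so over $k'$. So the equivalence classes defined
over $k$ form a subgroup of those defined over $k'$. The saturated
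classes over $k'$ generate a finitely generated monoid. By Dickson's
Lemma, its intersection with the subgroup is finitely generated. This
intersection consists of b-free classes, so every indecomposable
saturated class over $k$ is one of its generators.
\end{proof}

We assume from now on that $k$ is uncountable and algebraically closed,
and that $(X/S,B)$ is a Fano pair. Lemma~\ref{field} will also allow us
to apply induction to generic fibers.

\subsection{Two lemmas on sections}

\begin{lem}\label{van}
Let $\bD$ be $\R$-b-Cartier, and let $\pi$ be an $S$-morphism from a
model of $X$ to a variety $T$ projective over $S$.
\begin{itemize}
\item[(1)] If $\bD+H$ is b-nef and big, then $H^j(T,\pi_*\cJ(\bD))=0$
for $j>0$.
\item[(2)] If $\bN$ is b-free and $\bD+H-n\bN$ is b-nef and big, then
$J(\bD+\bN)=H^0(\bN)\cdot J(\bD)$. If moreover $\bN$ is a very ample
divisor on $T$, then $\pi_*\cJ(\bD)$ is globally generated.
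\end{itemize}
\end{lem}

\begin{proof}
On a suitable log resolution $Y$, the sheaf $\cJ(\bD)$ is given by
$K_Y+\lceil\bD_Y+H\rceil$. So (1) is Kawamata--Viehweg vanishing, over
$T$ and over $S$. By (1), the direct image of $\cJ(\bD)$ under the
morphism $Y\to\mathbb P^l_S$ defined by $\bN$ is $0$-regular. Thus (2)
is Mumford's theorem (\cite{La}, Section 1.8).
\end{proof}

\begin{lem}\label{loj}
Let $\bM$ be b-free, let $\pi\colon X\to T$ be a contraction, and let
$G\ge0$ be a Cartier divisor on $T$ with
$\pi_*\cJ(\bM)\subseteq\pi_*\cO_X(\bM+G)$. Let $U\subseteq T$ be open,
$g\in k(X)^\times$ and $q\ge1$. Assume that
$$
(g)+\bM\ge0\ \text{ over }U\setminus G,\qquad
(g)+\bM+qA>0\ \text{ over }U.
$$
Then $(g)+\bM+2qG\ge0$ over $U$.
\end{lem}

\begin{proof}
We work over $U$. Let $\tau\ge0$ be the least integer with
$(g)+\bM+\tau G\ge0$. A convex combination gives
$(g)+\bM+(1-1/q)\tau G+A>0$. If $\tau\ge2q$, then $g$ is a section of
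$\cJ(\bM+(\tau-2)G)$, hence of $\cO_X(\bM+(\tau-1)G)$. This contradicts
the choice of $\tau$.
\end{proof}

If $\bM$ is saturated, Lemma~\ref{loj} applies to $T=S$ and any $G$.

\subsection{Sizes and limits}

Fix a nonsingular projective compactification of $X$ and a projective
embedding, and measure the degree of a divisor by that of its closure.
The \emph{size} of an $\R$-b-Cartier b-divisor is
$$
\Vert\bD\Vert=\inf\{\deg\Gamma;\ \Gamma\text{ is an $\R$-divisor on $X$
and }-\Gamma\le\bD\le\Gamma\}.
$$
Other choices of model or embedding change it by a bounded factor, and
pullback by a fixed fibration increases it by at most a bounded factor.
Multiplicities are bounded by degrees, and $A$ is at least a positive
multiple of the log discrepancy function of $(X,0)$. Hence there is a
constant $C$ with
\begin{equation}\label{izumi}
\vert\bD\vert\le C\Vert\bD\Vert A .
\end{equation}
Also, $H+D$ is ample if $D$ is a divisor of small size.

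We fix a non-principal ultrafilter on $\N$. Limits in $i$, and the
symbols $O$ and $o$, refer to it, and \emph{almost all} $i$ means all
$i$ in some member of it. Statements about sequences are understood for
almost all $i$. Given irreducible subvarieties $\Sigma_i$ of a scheme of
finite type, their \emph{hull} is the smallest closed subset $\Sigma$
containing almost all of them. It is irreducible, and each dense open
subset of $\Sigma$ meets almost all $\Sigma_i$.

\section{Rigidity}

Let $F\subset X$ be reduced, closed, of pure codimension $d\ge1$, with no
component in $\Supp B$. Let $u\colon\tilde F\to X$ be a resolution of
$F$ on which the preimage of $\Supp B$ has simple normal crossings. Then
$$
\Omega(F)=H^0(\tilde F,K_{\tilde F}-u^*K-\lfloor u^*B\rfloor)
$$
is a space of rational sections of the determinant of the normal bundle
of $F$. As for multiplier ideals, it does not depend on the resolution.

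\begin{lem}\label{res}
Let $(F_y)_{y\in\Sigma}$ be a flat family over a variety, whose general
member is as above. For every $y$ in a dense open subset of $\Sigma$,
the normal fields $\xi_1,\ldots,\xi_d$ induced by any $d$ vectors of
$T_y\Sigma$ satisfy $\xi_1\wedge\cdots\wedge\xi_d\in\Omega(F_y)$.
\end{lem}

\begin{proof}
After shrinking $\Sigma$, it is nonsingular and there is a smooth family
of resolutions $\cF\to\Sigma$, with a morphism $u\colon\cF\to X$, such
that the reduced divisor $E=u^{-1}(\Supp B)$ has relative simple normal
crossings. We may assume that the vectors are independent. Restrict
$\cF$ to a smooth $d$-dimensional germ tangent to them. On the fiber
over $y$, the Jacobian of $u$ is then $\xi_1\wedge\cdots\wedge\xi_d$.
Logarithmic forms pull back to logarithmic forms, so the Jacobian
vanishes along $u^*(\Supp B)-E$. This divisor is at least
$\lfloor u^*B\rfloor$, since the coefficients of $B$ are less than $1$.
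\end{proof}

We say that $(X,B)$ is \emph{log smooth} over a nonsingular variety if
$X$ and all strata of $\Supp B$ are smooth over it.

\begin{lem}\label{ass}
There is a finite set $\cP$ of primes of $R$ which, for every saturated
$\bM$, contains all non-zero associated primes of
$H^0(X,\bM_X)/H^0(\bM)$. It is disjoint from every nonsingular open
subset of $S$ over which $(X,B)$ is log smooth.
\end{lem}

\begin{proof}
Let $\cP$ be the set of non-zero primes $\fp$ which are centers of
valuations $v$, exceptional over $X$, with $A(v)\le v(\fp)$. Suppose
$\fp\ne0$ is the annihilator of the class of $g\in H^0(X,\bM_X)$. Then
$g\notin J(\bM)_\fp$. So some $v$, whose center is a prime contained in
$\fp$, satisfies $v(g)+\bM(v)+A(v)\le0$. It is exceptional over $X$.
Since $\fp g\subseteq H^0(\bM)$, we get $v(\fp)\ge A(v)>0$. Thus
$\fp\in\cP$.

Let $\fp\in\cP$, with valuation $v$. Let $\phi$ be a morphism from a
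neighborhood of $\fp$ to a nonsingular variety, over which $(X,B)$ is
log smooth. We claim that $\phi(\fp)$ is the generic point. Otherwise,
let $t$ be a regular parameter at $\phi(\fp)$. The pair $(X,B+(t))$ is
purely log terminal at the center of $v$, so $A(v)>v(t)\ge v(\fp)$, a
contradiction.

Taking $\phi$ to be the identity gives the last assertion. If $\cP$ is
infinite, let $Z$ be a minimal closed subset containing infinitely many
of its points. Then $Z$ is irreducible, and the non-generic points of
$Z$ which lie in $\cP$ are dense in $Z$. Choose
$\phi\colon S\to\mathbb A^{\dim Z}$ dominant on $Z$. By generic
smoothness, one of these points contradicts the claim.
\end{proof}

\begin{prop}\label{rigid}
\begin{itemize}
\item[(1)] If $S$ is a point, the saturated $\bM$ with $\deg\bM_X$
bounded form finitely many linear equivalence classes.
\item[(2)] For any $S$ and any divisor $\Theta\ge0$ on $X$, only
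finitely many saturated $\bM$ satisfy $\vert\bM\vert\le\Theta$.
\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1}. Let $\bM$ be saturated and $V=H^0(\bM)$. Let $g$ be general
in a finite dimensional subspace of $V$ with mobile b-divisor $\bM$, and
set $F=(g)+\bM_X$. On a log resolution $Y$ to which $\bM$ descends,
$\tilde F=(g)+\bM_Y$ is a resolution of $F$. By adjunction,
$\Omega(F)=H^0(\tilde F,\bM_Y+\lceil-B_Y\rceil)$. Since
$H^1(Y,\lceil-B_Y\rceil)=0$, saturation gives
\begin{equation}\label{omega}
\Omega(F)=V\vert_F .
\end{equation}

{\em Step 2}. If (1) fails, we obtain distinct linear systems
$\Sigma_i$ in a subscheme of finite type of $\Hilb(X)$. Let $\Sigma$ be
their hull. Lemma~\ref{res} applies at a general $F\in\Sigma_i$, so
$T_F\Sigma$ injects into $\Omega(F)$. By (\ref{omega}),
$\dim\Sigma\le\dim\Sigma_i$. Hence $\Sigma_i=\Sigma$ for almost all $i$,
which is absurd.

{\em Step 3}. Fix a divisor $M$ on $X$ and a finite dimensional subspace
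$W$ of $V'=H^0(X,M)$. We claim that only finitely many saturated $\bM$
with trace $M$ are generated by subspaces of $W$. Otherwise, take
distinct such $\bM_i$, and let $\Sigma\subseteq W$ be the hull of the
subspaces $\Sigma_i=W\cap H^0(\bM_i)$. Let $g\in\Sigma_i$ be general and
$\xi\in T_g\Sigma\subseteq W$. By Lemma~\ref{res} and (\ref{omega}),
$\xi$ agrees on $(g)+M$ with some $g'\in H^0(\bM_i)$. Then
$\xi-g'\in Rg$, so $\xi\in\Sigma_i$. Again $\Sigma_i=\Sigma$, which is
absurd.

{\em Step 4}. In (2), we may fix the trace $M$. By Lemma~\ref{ass}, the
submodule $V=H^0(\bM)$ of $V'$ is determined by its localizations at the
primes $\fp\in\cP\cup\{0\}$. We show by induction on the height of $\fp$
that there are finitely many possibilities for $V_\fp$.

We may fix $V_\fq$ for all $\fq\subsetneq\fp$ in $\cP\cup\{0\}$. Let
$V''$ be the intersection of $V'$ with these $V_\fq$. Shrink $S$ around
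$\fp$ so that all primes of $\cP$ are contained in $\fp$. Then $V''/V$
has no associated prime other than $\fp$. By (\ref{izumi}), there is an
integer $q$, independent of $\bM$, such that $(g)+\bM\ge-2\Theta>-qA$
for all $g\in V'$. By Lemma~\ref{loj}, $t^{2q}V''\subseteq V$ for all
$t\in\fp$. Hence
$$
\fp^lV''\subseteq V\subseteq V''
$$
with $l$ independent of $\bM$. Choose $S\to\mathbb A^e$ dominant and
generically finite on $\Spec R/\fp$, and pass to the geometric generic
fiber. There we have a finite disjoint union of Fano pairs, $\bM$ is
still saturated, and $V''/\fp^lV''$ is finite dimensional. So $V$ is
generated by a subspace of a fixed finite dimensional space, and Step 3
applies.
\end{proof}

\section{A fibration}

In this section $S$ is a point. Let $L$ be a nef and big $\Q$-divisor on
a nonsingular projective $n$-fold. Let $\Bs_t(L,x)$ be the intersection
of the supports of the effective $\Gamma\sim_\Q L$ with
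$\mult_x\Gamma>t$. It is the base locus of the corresponding subsystem
of a single $\vert qL\vert$. The \emph{successive minima}
$$
\epsilon_l(L)=\inf\{t\ge0;\ \codim_x\Bs_t(L,x)<l\}
$$
do not depend on the very general point $x$. They decrease with $l$, and
$\epsilon_{n+1}=0$.

\begin{thm}[\cite{AI}, Theorem 0.3 and Lemma 2.18]\label{AI}
We have $L^n\le n!\prod_{l=1}^n\epsilon_l(L)$. If $x$ is very general
and $F$ is a component of $\Bs_t(L,x)$ through $x$, then
$\mult_F\Gamma\ge\mult_x\Gamma-t$ for every effective $\Gamma\sim_\Q L$.
\end{thm}

\begin{prop}\label{fib}
Let $\bM_i$ be saturated, with $r_i=\bM_{i,X}\cdot H^{n-1}\to\infty$.
After passing to a higher model, there exist a contraction
$\pi\colon X\to T$ onto a nonsingular projective variety of positive
dimension, a very ample divisor $N$ on $T$, and $c>0$, such that:
\begin{itemize}
\item[(1)] On the generic fiber of $\pi$, the b-divisor $\bM_i$ is
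saturated and its trace has degree $o(r_i)$.
\item[(2)] $H^0(\bM_i-\lceil cr_i\rceil N)\ne0$.
\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1: a fibration depending on $i$}. On a log resolution $Y_i$ to
which $\bM_i$ descends, set $L_{i,j}=j\bM_i/r_i+H$ for $j\in\N$. As $j$
grows, the loci $\Bs_t(L_{i,j},x)$ decrease and the minima increase. Let
$d$ be the largest index such that $\lim_i\epsilon_d(L_{i,j})$ is
unbounded in $j$. Since $L_{i,j}^n\ge j$, we have $d\ge1$. Choose
$s>\sup_j\lim_i\epsilon_{d+1}(L_{i,j})$. If $j_i\to\infty$ slowly
enough, then $L_i=L_{i,j_i}$ satisfies
$$
\epsilon_{d+1}(L_i)<s,\qquad \epsilon_d(L_i)>4s .
$$

Let $x\in Y_i$ be generic over a countable algebraically closed field of
definition. Let $F_x$ be a component of $\Bs_s(L_i,x)$ through $x$, of
codimension $d$. It is also a component of $\Bs_{2s}(L_i,x)$. A very
general $x'\in F_x$ is again generic in $Y_i$, and Theorem~\ref{AI}
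gives $\Bs_s(L_i,x')\subseteq\Bs_{2s}(L_i,x)$. So $F_x$ is the only
component of $\Bs_s(L_i,x')$ through $x'$. All generic points are
conjugate. Hence $F_x$ is unique, and sending $x$ to the image of $F_x$
in $X$ defines a rational map to $\Hilb(X)$, whose general fibers are
the $F_x$. Let $\Sigma_i$ be the closure of its image. After blowing up
$Y_i$, this map induces a contraction $\pi_i\colon Y_i\to T_i$ onto a
nonsingular projective model of $\Sigma_i$.

{\em Step 2: its fibers are bounded}. Write $F=F_x$ and
$\epsilon_l=\epsilon_l(L_i)$. Starting with $Z_0=Y_i$, we construct
effective cycles $Z_l$ of codimension $l\le d$, all of whose components
contain $F$. There is an effective $\Gamma_l\sim_\Q L_i$ with
$\mult_x\Gamma_l>\frac34\epsilon_l$ which contains no component of
$Z_{l-1}$. Let $Z_l$ be the part of $Z_{l-1}\cdot\Gamma_l$ containing
$F$. We have $\mult_F\Gamma_l\ge\epsilon_l/2$, and $L_i$ is nef. Hence
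$$
2^{-d}\epsilon_1\cdots\epsilon_d\,(L_i^{n-d}\cdot F)\le
L_i^{n-d}\cdot Z_d\le L_i^n\le n!\,\epsilon_1\cdots\epsilon_d\,s^{n-d}.
$$
So $L_i^{n-d}\cdot F$ is bounded independently of $i$.

In particular $H^{n-d}\cdot F$ is bounded, and the $\Sigma_i$ have a
hull $\Sigma\subseteq\Hilb(X)$. Shrink $\Sigma$ as in the proof of
Lemma~\ref{res}, and let $u\colon\cF\to X$ be the family used there. Fix
a relatively very ample divisor on $\cF$. After shrinking again, it is
dominated on all fibers by a fixed multiple of $u^*H$, up to linear
equivalence. Let $\cF_i$ be the restriction of $\cF$ to a small
nonsingular open subset of $\Sigma_i$. It is birational to $X$, and we
may assume that $Y_i$ dominates it over that open set. By the bound
above, on the fibers of $\cF_i$ the trace of $\bM_i$ has degree
$O(r_i/j_i)$, and the trace of $L_{i,j}$ has degree at most a constant
$C_0$ for all $j\le j_i$.

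Let $\rho B$ be integral, with $\rho\in\Z_{>0}$. The crepant boundary on
$\cF_i$ has coefficients less than $1$ and differs from $u^*B$ by an
integral divisor. So it is at most $\{u^*B\}$, which has simple normal
crossings support and coefficients at most $1-1/\rho$. Therefore
$\rho A$ is at least the log discrepancy function of $(\cF_i,0)$, on
valuations centered on $\cF_i$.

{\em Step 3: isolating a fiber}. Fix a rational $\alpha\in(0,1)$ with
$\alpha\rho C_0<1$, then $t$ with $\alpha(t-s)\ge d+2$, and then $j$
with $\epsilon_d(L_{i,j})>t$ for almost all $i$. Let $y=\pi_i(x)$, so
that $F$ is the fiber over $y$. As $j\le j_i$, the fiber $F$ is a
component of both $\Bs_s(L_{i,j},x)$ and $\Bs_t(L_{i,j},x)$. Hence the
latter contains no fiber over a punctured neighborhood $U$ of $y$.

Let $q\Gamma$ be a general member of a subsystem of
$\vert qL_{i,j}\vert$ which has multiplicity greater than $qt$ at $x$
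and base locus $\Bs_t(L_{i,j},x)$. For each point of $\cF_i$ over $U$,
some member does not contain the fiber through it, so its trace has
multiplicity at most $qC_0$ there. Thus the fixed b-divisor of the
system is at most $q\rho C_0A$ over $U$. By Bertini's theorem on a log
resolution, and by Theorem~\ref{AI},
\begin{equation}\label{isol}
\alpha\Gamma<A\ \text{ over }U,\qquad \mult_F(\alpha\Gamma)\ge d+2 .
\end{equation}

{\em Step 4: jets}. We drop the index $i$. Let $\fm$ be the ideal of $y$
and set
$$
\cV=\pi_*\cO_Y(\bM_Y)\subseteq\cW=\pi_*\cJ(\bM).
$$
Both sheaves have space of global sections $V=H^0(\bM)$. Since $y$ is
general, $\cV$ is a subbundle of the vector bundle $\cW$ near $y$, and a
section of $\cW$ vanishing to order $b$ along $F$ lies in $\fm^b\cW$.
Moreover $A(\mult_F)=d$.

Suppose that $\bE\le\bM$, that $\bE+H$ is b-nef and big, and that
$\mult_F(\bM-\bE)\ge b+d-1$. Then $\cW'=\pi_*\cJ(\bE)$ lies in
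$\fm^b\cW$, and $H^1(\cW')=0$ by Lemma~\ref{van}. So sections of
$\cW/\cW'$ supported at $y$ lift to $V$. We obtain:
\begin{itemize}
\item[$(*)$] A germ of $\cW$ at $y$ which belongs to $\cW'$ away from
$y$ is congruent to an element of $V$ modulo $\fm^b\cW$.
\end{itemize}

Let $a\ge0$ be the largest integer such that $\cI_F^a(\bM_Y)$ is
generated near $F$ by its global sections, and let $\bM'$ be the mobile
b-divisor of these sections. After shrinking $U$, we have $\bM'=\bM$
over $U$, and $\mult_F(\bM-\bM')=a$. Let $\theta=\alpha j/r$, which is
less than $1/2$, and take
$$
\bE=(1-\theta)\bM'+\theta\bM-\alpha\Gamma,\qquad
b=\lfloor(1-\theta)a\rfloor+3 .
$$
Then $\bE+H\sim_\Q(1-\theta)\bM'+(1-\alpha)H$. By (\ref{isol}), $(*)$
applies, and $\cV\subseteq\cW'$ on $U$. Therefore
\begin{equation}\label{jets}
V\to\cV/\fm^b\cV\quad\text{is surjective.}
\end{equation}
By Nakayama's Lemma $a\ge b-1$, which forces $\theta a>1$. Thus $a>r/j$
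and $b\ge r/(2j)$.

Now apply $(*)$ to $\bE=(1-d/a)\bM+(d/a)\bM'$, with $1$ in place of $b$.
Here $\cW'=\cW$ on $U$, so $V$ generates $\cW$ at $y$. Hence $\cV=\cW$
generically, that is, $\bM$ is saturated on the generic fiber. By
Lemma~\ref{basic}(1), $\pi_*\cJ(0)$ has rank one.

{\em Step 5: the fibration does not depend on $i$}. Let $F_y\subset X$
be the image of $F$. By adjunction and Step 4,
$\Omega(F_y)\simeq H^0(F,\lceil-B_{Y_i}\rceil\vert_F)$ has dimension
one. A basis $\xi_1,\ldots,\xi_d$ of $T_y\Sigma_i$ is a basis of the
normal space at the generic point of $F_y$. By Lemma~\ref{res} and
Cramer's rule, every $\xi\in T_y\Sigma$ has constant coordinates in this
basis. Since $F_y$ is integral, a tangent vector to $\Hilb(X)$ is
determined by its value at the generic point. So $T_y\Sigma=T_y\Sigma_i$,
and $\Sigma_i$ is dense in $\Sigma$.

Thus almost all $\pi_i$ are birational to one fibration, which we
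realize as a contraction $\pi\colon X\to T$. Steps 2 and 4 prove (1).

{\em Step 6: counting sections}. We may assume that $Y_i$ dominates $X$.
Let $\ell_i$ be the rank of $\cV$. By (\ref{jets}),
$h^0(\bM_i)\ge c_1\ell_ir_i^d$ for a constant $c_1>0$. Fix a very ample
$N$, and let $\Pi\subset Y_i$ be the preimage of a general member of
$\vert N\vert$. Cut $\Pi$ with the pullbacks of $n-d$ general hyperplane
sections of $X$, obtaining a multisection $\Pi'$ of dimension $d-1$.
Then $h^0(\Pi',\bM_i)=O(r_i^{d-1})$. This is clear for $d=1$. For $d>1$
it follows from the bound $h^0(L)\le L^{d-1}+d-1$ for free and big $L$,
applied to $\bM_i$ plus a hyperplane section.

On each generic fiber of $\Pi\to\pi(\Pi)$, the sections of $\bM_i$ form
a space of dimension $\ell_i$. So a section on $\Pi$ vanishing on
$\ell_i$ general multisections is zero. For every $a\ge0$, it follows
that
$$
h^0(\bM_i-aN)-h^0(\bM_i-(a+1)N)\le h^0(\Pi,\bM_i)=O(\ell_ir_i^{d-1}).
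$$
This proves (2).
\end{proof}

\section{Approximation on the base}

In this section and the next, we assume $(F_m)$ for $m<n$. We fix a Fano
pair of dimension $n$, and a sequence of pairwise inequivalent saturated
b-divisors $\bM_i$.

\begin{prop}\label{normal}
After passing to a higher model and replacing the $\bM_i$ by equivalent
b-divisors, there exist a contraction $\pi\colon X\to T$ onto a
nonsingular variety projective over $S$, a very ample divisor $N\ge0$ on
$T$, a rational $c>0$, and integers $r_i\to\infty$, such that every
positive integer divides almost all $r_i$ and the b-divisors
$\bD_i=\bM_i/r_i$ have the following properties:
\begin{itemize}
\item[(a)] $\Vert\bD_i\Vert$ is bounded, and $\bD_i\ge0$ over the
generic point of $T$.
\item[(b)] $\bM_{i,X}=M_i'+\pi^*Z_i$, where $Z_i$ is an integral divisor
of bounded size on $T$, and $M_i'$ is supported by a fixed divisor and
has horizontal coefficients $o(r_i)$.
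\item[(c)] $\bD_i+(g_i)\ge cN$ for some $g_i\in k(X)^\times\otimes\Q$.
\item[(d)] If $\dim S>0$, then $Z_i=0$, the element $g_i$ lies in
$k(T)^\times\otimes\Q$ and does not depend on $i$, and
$\vert\bD_i\vert$ is at most a fixed divisor.
\item[(e)] $\bD_i$ does not converge in size to a real linear
combination of trivial b-divisors.
\end{itemize}
\end{prop}

\begin{proof}
The divisibility can always be arranged by increasing $r_i$ by a factor
$1+o(1)$.

{\em Step 1}. Suppose $S$ is a point. The degrees of the $\bM_{i,X}$
tend to infinity by Proposition~\ref{rigid}, so Proposition~\ref{fib}
applies. It gives (c), and (e) is clear by degrees. By induction and
Lemma~\ref{field}, after a linear equivalence we have
$\bM_i=\sum_ja_{ij}\bN_j$ on the generic fiber, with finitely many fixed
non-trivial b-free $\bN_j\ge0$. By Proposition~\ref{fib}(1),
$a_{ij}=o(r_i)$. So the vertical part of $\bM_{i,X}$ has numerical class
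$O(r_i)$.

Consider the vertical divisors modulo pullbacks of algebraically trivial
divisors. This group is finitely generated. Its map to $N^1(X)$ has
finite kernel, because a numerically trivial vertical divisor is the
pullback of a $\Q$-divisor, by Zariski's Lemma and negativity. Hence the
vertical part is the sum of a divisor with fixed support and
coefficients $O(r_i)$, and of $\pi^*Z_i$ with $Z_i$ algebraically
trivial. After a linear equivalence on $T$, the $Z_i$ have bounded size.
This gives (b). Since $-(g)\le\bM_i\le\bM_{i,X}$ for
$0\ne g\in H^0(\bM_i)$, it also gives (a).

{\em Step 2}. Suppose from now on that $\dim S>0$. We claim that the
group of Weil divisors modulo Cartier divisors on $S$ is finitely
generated. By Lemma~\ref{basic}(1) and vanishing, the derived direct
image of $\cO_X(\lceil-B\rceil)$ is $\cO_S$. So $\cO_S$ splits off the
derived direct image of $\cO_X$, and $S$ has rational
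singularities~\cite{Ko}. The Albanese map of a nonsingular projective
compactification of a resolution of $S$ is therefore a morphism on $S$.
Hence algebraically trivial divisors become Cartier on $S$, and our
group is a quotient of a N\'eron--Severi group.

{\em Step 3}. By induction, $\bM_i\sim\sum_ja_{ij}N_j$ on the generic
fiber of $X\to S$. On a higher model, we may take the $N_j$ to be fixed
free effective divisors on $X$, of positive degree on that fiber. Choose
$0\ne h\in R$ such that $(X,B)$ is log smooth over the nonsingular open
set $S^0=\{h\ne0\}$, and such that the components of $(h)$ generate the
group of Step 2. After an equivalence, $\bM_i=\sum_ja_{ij}N_j$ on the
generic fiber and the traces on $X$ agree over $S^0$. By
Lemma~\ref{ass}, the b-divisors agree over $S^0$. So for some integer
$r$ we have
\begin{equation}\label{sand}
0\le a_{ij}\le r,\qquad \Big\vert\bM_i-\sum_ja_{ij}N_j\Big\vert\le r(h).
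\end{equation}
Choose $\bM_i$ in its class, and the $a_{ij}$, so that $r$ is minimal.
By Proposition~\ref{rigid}, these minima tend to infinity. Adjusted for
divisibility, they are our $r_i$.

Let $a_j=\lim_ia_{ij}/r_i$. The free divisor $\sum_{a_j>0}N_j$ defines a
contraction over $S$. Let $T$ be a resolution of its target, and pass to
a higher model which maps to $T$. This divisor is the pullback of a big
divisor $N'$ on $T$, and $\bD_i\ge c'N'-(h)$ for some $c'>0$. Kodaira's
Lemma and (\ref{sand}) give (a)--(d).

{\em Step 4}. Suppose (e) fails. By degrees on the generic fiber, all
$a_j$ vanish. So the limit is supported by $(h)$. This is a rational
linear condition, hence the limit is a real combination of trivial
divisors supported by $(h)$. After subtracting such a trivial divisor
from $\bM_i$, the b-divisor $\bM_i-\sum_ja_{ij}N_j$ has size $o(r_i)$.
It is at most its trace on $X$, hence at most $o(r_i)(h)$. By
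(\ref{izumi}) and Lemma~\ref{loj}, applied to the sections of
$\sum_ja_{ij}N_j$, it is at least $-o(r_i)(h)$. This contradicts the
minimality in (\ref{sand}).
\end{proof}

Properties (a)--(e) persist on higher models of $X$ and $T$, with new
$N$, $c$ and $g_i$. For (b), note that $0\le\bM_i\le\bM_{i,X}$ over the
generic point of $T$. We say that $\pi$ is \emph{prepared} if it factors
birationally through a normal variety $X_0$, projective and
equidimensional over $T$. By flattening, this can be achieved over every
sufficiently high nonsingular model of $T$. Assume it holds.

Define a $\Q$-divisor $D_i$ on $T$ by
$$
\mult_PD_i=\max_E\frac{\mult_E\bD_i}{\mult_E\pi^*P},
$$
where $E$ runs over the prime divisors of $X$ mapping onto $P$. By (a)
and (b), $D_i-Z_i/r_i$ has fixed support and bounded coefficients. So
$D_i$ converges in size to an $\R$-divisor $D$. Every prime divisor of
$X_0$ is horizontal or maps onto a divisor. Comparing traces on $X_0$,
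and using that $\bM_i$ is b-free, we get
\begin{equation}\label{upper}
\bD_i\le D_i+\eta_i\Theta .
\end{equation}
Here $\Theta\ge0$ is a fixed Cartier divisor on $X_0$, and the $\eta_i$
are positive rational numbers tending to zero.

\begin{lem}\label{rel}
The sheaf $\pi_*\cJ(0)$ has rank one. There are effective divisors $G_i$
on $T$, of bounded degree and independent of $i$ if $\dim S>0$, such
that:
\begin{itemize}
\item[(1)] $\pi_*\cJ(\bM_i)\subseteq\pi_*\cO_X(\bM_i+G_i)$.
\item[(2)] Over $T\setminus G_i$, the pair $(X,B)$ is log smooth,
$D_i=0$ and $\bM_i\ge0$.
\end{itemize}
\end{lem}

\begin{proof}
By (c) and (\ref{upper}),
$$
0\le\bF_i:=\tfrac{2n}c\big(\bD_i+(g_i)-cN\big)\le
\Gamma_i:=\tfrac{2n}c\big(D_i+\eta_i\Theta+(g_i)-cN\big).
$$
We first find $G_i$ with $\Gamma_i<A+G_i$. For $\dim S>0$ this is clear
from (d). If $S$ is a point, then $\pi_*\cJ(0)$ has rank one by
Proposition~\ref{fib}(1). Its subsheaf $\pi_*\cJ(-\Gamma_i)$ is
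non-zero, since $\Gamma_i$ has degree $o(1)$ on the generic fiber. For a
fixed large integer $l$, the divisor $H-\Gamma_i+(l-n)N$ is ample. By
Lemma~\ref{van}, some $f_i\in k(T)^\times$ satisfies
$(f_i)+lN+A>\Gamma_i\ge0$. The negative part of $(f_i)+lN$ is then at
most a fixed divisor, so its positive part $G_i$ has bounded degree.

The b-divisor $\bM_i-\bF_i-2nN$ is b-nef. By Lemma~\ref{van}, the sheaf
$\pi_*\cJ(\bM_i-\bF_i-nN)$ is globally generated. It contains
$\pi_*\cO_X(\bM_i-nN-G_i)$, and its global sections lie in
$H^0(\bM_i-nN)$ by Lemma~\ref{basic}(1). So $\bM'=\Mob H^0(\bM_i-nN)$
satisfies
$$
\bM_i-G_i\le\bM'+nN\le\bM_i .
$$
By Lemma~\ref{van} again, $\pi_*\cJ(\bM'+nN)$ is globally generated. It
contains $\pi_*\cJ(\bM_i-G_i)$, and its global sections lie in
$H^0(\bM_i)$. This proves (1). In particular $\bM_i$ is saturated on the
generic fiber, which gives the rank assertion in all cases.

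By (b), we may enlarge $G_i$ so that, over its complement, $(X,B)$ is log
smooth and $\bM_{i,X}$ has no vertical component. Over affine open
subsets of this complement $\bM_i$ is saturated, so
$\pi_*\cO_X(\bM_{i,X})/\pi_*\cO_X(\bM_i)$ is torsion free there by
Lemma~\ref{ass}. By (a), the class of $1$ in it vanishes generically.
Hence it vanishes, which proves (2).
\end{proof}

\begin{prop}\label{approx}
The divisor $D$ is big, and its formation commutes with push-forward
between prepared models. There is a constant $C$ with the following
property. For every large integer $m$ there is a b-free and big b-divisor
$\bN_m$ of $T$ with
$$
\Vert\bN_{m,T}-mD\Vert\le C,
$$
such that for almost all $i$ we have $m\bD_i\ge\bN_m+(f_i)$, where
$f_i\in k(T)^\times$ and $\Vert(f_i)\Vert\le C$.
\end{prop}

\begin{proof}
{\em Step 1}. Fix $m\ge1$, and set
$\cI_m=\pi_*\cJ(m\bD_i-m\eta_i\Theta)$. By (\ref{upper}) and
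Lemma~\ref{rel}, this is a subsheaf of $k(T)$, contained in $\cO_T$
outside $G_i$. Since $H-m\eta_i\Theta$ is ample, $\cI_m(nN)$ is globally
generated. If $f$ is a local section of $\cI_m$ and $q=r_i/m$, then
Lemma~\ref{loj} applies to $f^q$, $\bM_i$ and $G_i$. Therefore
\begin{equation}\label{incl}
\cI_m\subseteq\pi_*\cO_X(m\bD_i+2G_i).
\end{equation}

{\em Step 2}. We claim that $\cI_m$ contains
$\cO_T(\lfloor mD_i\rfloor)$ at the generic point of each prime divisor
$P$. We work over this point. For general $g\in H^0(\bM_i)$, set
$$
F=(g)/r_i+D_i+\eta_i\Theta .
$$
This divisor on $X$ is effective by (\ref{upper}), and is numerically
equivalent to $\eta_i\Theta$ over $T$. Let $c_l$ be its coefficients at
the components $E_l$ of $\pi^*P$. By the definition of $D_i$, one of
them equals $\eta_i\mult_{E_l}\Theta$.

All multiplicities of $F$ are $O(\eta_i)$, uniformly in $P$. This is
clear if $\pi$ is birational, so let $e\ge1$ be its relative dimension.
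For all $P$ outside a fixed finite set, the fiber is smooth and not
contained in $F$, and we use the degree of $F$ on it. For each remaining
$P$, let $F^h$ be the horizontal part of $F$. Intersecting in the fiber
gives
$$
F^h\cdot E_l\cdot H^{e-1}+\sum_{j\ne l}c_j\,E_j\cdot E_l\cdot H^{e-1}
=O(\eta_i)+O(c_l).
$$
The fiber is connected, so all $c_l$ are $O(\eta_i)$. Then so is the
degree of $F^h$ on each $E_l$, which bounds its multiplicities.

Hence $m\bD_i-m\eta_i\Theta\ge mD_i-mF>mD_i-A$, proving the claim. We
also see that the ratio $\mult_E\bD_i/\mult_E\pi^*P$ tends to $\mult_PD$
for every $E$ over $P$. This gives the compatibility with push-forward.

{\em Step 3}. We claim that there are an integer $m_0$ and very ample
divisors $N_i$ on $T$, of bounded size, such that
\begin{equation}\label{big}
m_0\bD_i\ge N_i+nN+2G_i .
\end{equation}
For $\dim S>0$ this follows from (c) and (d). Let $S$ be a point, and set
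$\bE=m(cN-(g_i)-\eta_i\Theta)$. By (c), $\pi_*\cJ(\bE)\subseteq\cI_m$.
This subsheaf is non-zero, since $(g_i)$ has size $o(1)$ on the generic
fiber by (b) and (c). By Lemma~\ref{van}, its twist by $-lN$ is globally
generated for $l=\lfloor mc\rfloor-n$. If $f$ is a non-zero section of
this twist, (\ref{incl}) gives
$$
m\bD_i\ge lN-(f)-2G_i .
$$
The $G_i$ are bounded, so $N_i=(l-n)N-(f)-4G_i$ is very ample for a
fixed large $m=m_0$. It has bounded size, because it has bounded degree
and is at most $m_0D_i$.

By (\ref{big}), $m_0D-nN$ is pseudo-effective. So $D$ is big.

{\em Step 4}. Let $m>m_0$ and $\bI=\Mob H^0(\cI_{m-m_0}(nN))$. By
(\ref{incl}) and (\ref{big}), $\bI+N_i\le m\bD_i$. The horizontal
coefficients of $m\bD_{i,X}$ are less than $1$, so
$H^0(m\bD_i)\subset k(T)$. Its mobile b-divisor $\bN_{i,m}$ is thus a
b-divisor of $T$. It is at least $\bI+N_i$, hence big. By Step 2,
$$
(m-m_0)D_i-G_i+nN+N_i\le(\bN_{i,m})_T\le mD_i .
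$$
So $\Vert(\bN_{i,m})_T-mD\Vert$ is bounded independently of $m$, for
almost all $i$.

By Lemma~\ref{basic}(2), $\bN_{i,m}$ is saturated on $X$. If $S$ is a
point, its degree is bounded in $i$. If $\dim S>0$ and $m$ is large, it
lies between two fixed divisors, by (c) and (d). By
Proposition~\ref{rigid}, almost all $\bN_{i,m}$ are linearly equivalent.
Take one of them which satisfies the above bound as $\bN_m$. The bound on
traces then bounds $\Vert(f_i)\Vert$.
\end{proof}

\section{Semiampleness of the limit}

The next lemma says that, in the limit, saturation detects only the
divisors of log discrepancy at most one. We write a divisor as
$B^+-B^-$, with $B^+,B^-$ effective and without common components.

\begin{lem}\label{val}
Let $T$ be nonsingular and projective over $S$. Let $B_T$ have simple
normal crossings support and coefficients less than $1$, and assume that
the components of $B_T^+$ are disjoint. Let $\bN$ be b-free and big, and
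let $\bQ_i\ge q_i\bN$ be saturated with respect to $(T,B_T)$, for
integers $q_i\to\infty$. Let $\varphi\in k(T)^\times\otimes\R$ be such
that $(\varphi)+\bN_T$ is effective outside $\Supp B_T^-$.

Then for every $\epsilon>0$ there is an $\R$-divisor $\Gamma\ge0$ of
degree at most $\epsilon$ such that $(\varphi)+\bQ_i/q_i+\Gamma\ge0$ for
almost all $i$.
\end{lem}

\begin{proof}
{\em Step 1}. Let $A_T$ be the log discrepancy function. Let $\cK$ be the
closure of $\{v;\ A_T(v)\le1\}$ under pointwise convergence on
$k(T)^\times$. It is compact by (\ref{izumi}) and Tychonoff's theorem.
It consists of real valuations with center on $T$. Every b-Cartier
b-divisor, being a difference of b-free ones, is a continuous function on
$\cK$.

After a linear equivalence, we may assume $\bN\ge0$. Since $\bN$ is big,
the non-zero elements of $\bigcup_lH^0(l\bN)$ generate the group
$k(T)^\times$, which we write additively. Let $\Lambda$ be a subgroup
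generated by finitely many of them, with $\varphi\in\Lambda_\R$. The
closed convex sets
$$
\square_i=\{x\in\Lambda_\R;\ (x)+\bQ_i/q_i\ge0\}
$$
contain a fixed polytope with non-empty interior. Let $\square$ be the
closed convex set of points whose distance to $\square_i$ tends to zero.
Each interior point of $\square$ has a neighborhood contained in almost
all $\square_i$. So it suffices to prove that for every
$\lambda\in(0,1)$ there is $\Lambda$ with $\lambda\varphi\in\square$.
Suppose that this fails for some $\lambda$.

{\em Step 2}. Fix $\Lambda$. A closed convex set with non-empty interior
is the intersection of its tangent half-spaces (\cite{Ro}, Theorem
18.8). So there is a boundary point $x$ of $\square$, with a unique
supporting half-space $\{e\ge e(x)\}$, such that
$e(\lambda\varphi)<e(x)$.

Let $u\in\Lambda$ with $e(u)>0$. For small $\delta>0$, the point
$x+\delta u$ is interior to $\square$, and $x-\delta u\notin\square$.
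Moving in steps of $u$ through a lattice point closest to $q_ix$, we
find $a_i\in\Lambda$ such that
$$
a_i/q_i\to x,\qquad a_i\notin q_i\square_i,\qquad a_i+u\in q_i\square_i .
$$
By saturation, there is a valuation $v_i$ with $A_T(v_i)=1$ and
$v_i(a_i)+\bQ_i(v_i)\le-1$. It follows that $v_i(u)\ge1$. Let
$v=\lim v_i\in\cK$. For $x'$ interior to $\square$, we have
$v_i(x')\ge-\bQ_i(v_i)/q_i\ge v_i(a_i)/q_i$. In the limit,
$$
v(u)\ge1,\qquad v(x')\ge v(x),\qquad v(x)+\bN(v)\le0 .
$$
Hence $v\vert_\Lambda=\sigma e$ for some $\sigma>0$. By compactness,
$\sigma$ is bounded independently of $u$. Since $\sigma e(u)\ge1$, the
group $e(\Lambda)$ is discrete.

Now choose $u$ such that $e(u)$ generates $e(\Lambda)$. Then
$w_\Lambda=v/v(u)$ belongs to $\cK$, takes integer values on $\Lambda$,
and satisfies
$$
\lambda w_\Lambda(\varphi)+\bN(w_\Lambda)<0 .
$$

{\em Step 3}. Let $w\in\cK$ be a cluster point of the $w_\Lambda$, as
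$\Lambda$ increases. It takes integer values on $k(T)^\times$. For
$\Lambda$ containing a fixed subgroup, the numbers $w_\Lambda(\varphi)$
are negative and belong to a finite set. So $w(\varphi)<0$, and
\begin{equation}\label{viol}
w(\varphi)+\bN(w)<\lambda w(\varphi)+\bN(w)\le0 .
\end{equation}

Let $\xi$ be the center of $w$. Choose regular parameters
$t_1,\ldots,t_l$ at $\xi$ such that $B_T=\sum_jb_j(t_j)$ near $\xi$, and
set $\Delta=\sum_j(1-b_j)(t_j)$. The pair $(T,B_T+\Delta)$ is log
canonical near $\xi$. So there is an effective divisor $\Delta'$, not
containing $\xi$, with $\Delta-\Delta'\le A_T$. By continuity,
$$
\sum_j(1-b_j)w(t_j)\le1 .
$$
All $w(t_j)$ are positive integers, and at most one $b_j$ is positive.
Hence $l=1$ and $b_1\ge0$. Thus $w$ is a multiple of the valuation of a
prime divisor of $T$ outside $\Supp B_T^-$. This contradicts
(\ref{viol}).
\end{proof}

\begin{thm}\label{limit}
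The b-divisors $\bD_i$ of Proposition~\ref{normal} converge in size to a
b-semiample $\R$-b-divisor.
\end{thm}

\begin{proof}
{\em Step 1}. Choose a small rational $\gamma>0$ and a general effective
$\Delta\sim_\Q H-\gamma\pi^*N$. The pair $(X,B+\Delta)$ is Kawamata log
terminal, and $K+B+\Delta\sim_\Q-\gamma\pi^*N$. By Lemma~\ref{rel},
$\pi_*\cO_X(\lceil\bA(X,B+\Delta)\rceil)$ has rank one. For such a
fibration, \cite{A2}, Theorem 2.7, states that the sum of the canonical
and discriminant b-divisors is $\Q$-b-Cartier, and that the moduli
b-divisor is b-nef/$S$.

Let $T_0$ be a sufficiently high nonsingular model of $T$, with
discriminant $B_0$. Then $(T_0,B_0)$ is Kawamata log terminal, and
$H_0=-(K_{T_0}+B_0)$ is nef and big. By the definition of the
discriminant, its log discrepancy function satisfies
$A_0(v\vert_{k(T)})\le A(v)$ for every vertical $v$. Consequently
$$
\bQ_i=\Mob\big(H^0(\bM_i)\cap k(T)\big)
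$$
is saturated with respect to $(T_0,B_0)$. The intersection is non-zero by
Proposition~\ref{approx}. Blowing up further, we may assume that $T_0$
is the base of a prepared model, that $B_0$ has simple normal crossings
support, and that the components of $B_0^+$ are disjoint (\cite{KM},
Proposition 2.36). Let $D_0$ be the big divisor on $T_0$ given by
Proposition~\ref{approx}.

{\em Step 2}. For small $\delta>0$, set $D^+=D_0+\delta^{-1}B_0^-$. By
Kodaira's Lemma,
$$
\delta D^+=K_{T_0}+B_0^++H_0+\delta D_0\sim_\R K_{T_0}+\Delta_0,
$$
where $\Delta_0$ is effective and big and $(T_0,\Delta_0)$ is Kawamata
log terminal. Since $D^+$ is big, this pair has a minimal model over $S$
(\cite{BCHM}, Theorem 1.2), which is good by the Base Point Free Theorem.
Thus there is a birational map $T_0\dashrightarrow T_1$ which extracts
no divisor, with $T_1$ $\Q$-factorial, and with the following property.
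If $\mu\colon T\to T_0$ and $\nu\colon T\to T_1$ form a common
resolution, then
$$
P=\nu^*\nu_*\mu^*D^+
$$
is semiample and big, and $P\le\mu^*D^+$. From now on $T$ is such a
resolution, $\pi$ is prepared, and $D$ and $\bN_m$ are given by
Proposition~\ref{approx} on $T$. We have $\mu_*D=D_0$. We show that
$\bD_i\to P$.

{\em Step 3}. By negativity, $\bN_{m,T}\le\nu^*\nu_*\bN_{m,T}$. Dividing
by $m$ and passing to the limit gives $D\le\nu^*\nu_*D$. Every prime
divisor of $T_1$ appears on $T_0$, and $D_0\le D^+$. Hence $D\le P$. By
(\ref{upper}), $\bD_i-P$ is bounded above by a divisor of size $o(1)$.

{\em Step 4}. Fix a large $m$. There is $\Gamma\ge0$ on $T_0$, of degree
$O(1/m)$, with $\bN_{m,T_0}/m\ge D_0-\Gamma$. As $P$ is big, it
dominates a positive multiple of a hyperplane section, up to a fixed
$\R$-linear equivalence. On the compactification, a multiple $O(1/m)$ of
this section minus the closure of $\mu^*\Gamma$ is ample. So there are
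$\epsilon=O(1/m)$ in $(0,1)$ and $\psi\in k(T)^\times\otimes\R$ with
$$
\epsilon P+(\psi)\ge\mu^*\Gamma,\qquad\Vert(\psi)\Vert=O(1/m).
$$

As $P$ is semiample, $P=\max_\beta-(\varphi_\beta)$ as b-divisors, for
finitely many $\varphi_\beta\in k(T)^\times\otimes\R$. The trace on
$T_0$ of
$$
(1-\epsilon)(\varphi_\beta)+(\psi)+\bN_m/m
$$
is at least $D_0-\mu_*P\ge-\delta^{-1}B_0^-$. With $q_i=r_i/m$,
Proposition~\ref{approx} gives $\bQ_i-q_i(f_i)\ge q_i\bN_m$. Apply
Lemma~\ref{val} on $T_0$ to these saturated b-divisors and to each
$m((1-\epsilon)\varphi_\beta+\psi)$. We find that, for almost all $i$,
$$
\bD_i\ge\bQ_i/r_i\ge(1-\epsilon)P-(\psi)+(f_i)/m-\Gamma',
$$
where $\Gamma'\ge0$ has degree at most $1/m$. So $\bD_i-P$ is bounded
below by a divisor of size $O(1/m)$. Since $m$ is arbitrary,
$\Vert\bD_i-P\Vert\to0$.
\end{proof}

\section{Finite generation and confinement}

\begin{proof}[Proof of Theorem~\ref{M}]
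We prove $(F_n)$ by induction, the case $n=0$ being trivial. Suppose that
the $\bM_i$ are pairwise inequivalent, saturated and indecomposable.
Normalize them as in Proposition~\ref{normal}. By Theorem~\ref{limit},
there are a b-semiample $P$ and divisors $\Gamma_i\ge0$ on $X$ such that
$$
\vert\bD_i-P\vert\le\Gamma_i,\qquad\deg\Gamma_i\to0 .
$$
By Proposition~\ref{normal}(e), there are a non-trivial b-free $\bN$ and
$C>0$ such that $CP-(n+1)\bN$ is b-nef. Set
$$
\bE_i=\bM_i-C(\bD_i-P+\Gamma_i).
$$
By (\ref{izumi}), $\bM_i-A<\bE_i\le\bM_i$. So saturation gives
$J(\bE_i)=H^0(\bM_i)$. On the other hand,
$$
\bE_i+H-(n+1)\bN=\Big(1-\frac C{r_i}\Big)\bM_i+\big(CP-(n+1)\bN\big)
+(H-C\Gamma_i)
$$
is b-nef and big. By Lemma~\ref{van}(2),
$H^0(\bM_i)=H^0(\bN)\cdot J(\bE_i-\bN)$. Therefore
$$
\bM_i=\bN+\Mob J(\bE_i-\bN).
$$
Being indecomposable, $\bM_i$ is equivalent to $\bN$ for almost all $i$.
This is a contradiction.
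\end{proof}

\begin{proof}[Proof of Theorem~\ref{CCS}]
Let $Y$ be a log resolution to which $\bN_1,\ldots,\bN_p$ descend, and on
which the components of $B_Y^+$ are disjoint. Then (1) follows from
Theorem~\ref{M}. Choose $c\in(0,1)$ such that $b+c<1$ for every
coefficient $b$ of $B_Y$. A general $D\in\vert\bM_Y\vert$ is nonsingular
and transverse to $B_Y$. So $B_Y^++cD$ has simple normal crossings
support and multiplicity less than $1$ at every point. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FGA}]
Let $(\bM_i)$ be the mobile sequence of $\cL$. Asymptotic saturation
means that $J(j\bM_i/i)\subseteq H^0(\bM_j)$ for all multiples $i,j$ of
some positive integer $I$. Taking $i=j$ shows that
$\bM_j\in\mathfrak M$ for $I\vert j$. So these $\bM_j$ descend to the
model $Y$ of Theorem~\ref{CCS}.

We use \cite{A1}, Theorem 3.3, with $r=0$. It states that on a Kawamata
log terminal pair $(Y,B_Y)$ with $-(K_Y+B_Y)$ nef/$S$ and big/$S$, a
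bounded asymptotically saturated algebra whose mobile b-divisors descend
to $Y$ is finitely generated. Hence the truncation $\bigoplus_j\cL_{Ij}$
is finitely generated, and so is the domain $\cL$.

For sufficiently divisible $j$, the map $X\dashrightarrow\Proj\bar\cL$ is
the contraction over $S$ defined by $\bM_j$. If $\bM_j$ is equivalent to
$\sum_la_l\bN_l$, this contraction depends only on the set
$\{l;\ a_l>0\}$. So there are at most $2^p$ such maps.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[A1]{A1} F. Ambro, {\em A semiampleness criterion},
arXiv preprint, November 2004.

\bibitem[A2]{A2} F. Ambro, {\em Shokurov's boundary property},
J. Differential Geom. {\bf 67} (2004), 229--255.

\bibitem[A3]{A3} F. Ambro, {\em Asymptotically saturated toric algebras},
arXiv:math/0507350.

\bibitem[AI]{AI} F. Ambro, A. Ito, {\em Successive minima of line bundles},
Adv. Math. {\bf 365} (2020), 107045; arXiv:1901.09341.

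\bibitem[Ba]{Ba} F. Balla\"y, {\em Lower bounds for Seshadri constants via
successive minima of line bundles}, arXiv:2203.07149.

\bibitem[Bi]{Bi} C. Birkar, {\em On Shokurov's log flips: the
3-dimensional case}, arXiv:math/0303210.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan,
{\em Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

\bibitem[Co]{Co} A. Corti (ed.), {\em Flips for 3-folds and 4-folds},
Oxford University Press, 2007.

\bibitem[De]{De} J.-P. Demailly, {\em Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. {\bf 1} (1992),
361--409.

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, {\em Local
positivity of ample line bundles}, J. Differential Geom. {\bf 42} (1995),
193--219.

\bibitem[HM]{HM} C. Hacon, J. McKernan, {\em Existence of minimal models
for varieties of log general type II}, J. Amer. Math. Soc. {\bf 23}
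(2010), 469--490.

\bibitem[HK]{HK} J.-M. Hwang, J. Keum, {\em Seshadri-exceptional
foliations}, Math. Ann. {\bf 325} (2003), 287--297.

\bibitem[JM]{JM} M. Jonsson, M. Musta\c t\u a, {\em Valuations and
asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier
{\bf 62} (2012), 2145--2209.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, {\em Birational geometry of
algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Ko]{Ko} S. Kov\'acs, {\em A characterization of rational
singularities}, Duke Math. J. {\bf 102} (2000), 187--191.

\bibitem[La]{La} R. Lazarsfeld, {\em Positivity in algebraic geometry
I, II}, Springer, 2004.

\bibitem[Na]{Na} M. Nakamaye, {\em Seshadri constants at very general
points}, arXiv:math/0403313.

\bibitem[Ro]{Ro} R. T. Rockafellar, {\em Convex analysis},
Princeton University Press, 1970.

\bibitem[Sh]{Sh} V. V. Shokurov, {\em Prelimiting flips},
Tr. Mat. Inst. Steklova {\bf 240} (2003), 82--219.

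\end{thebibliography}

\end{document}
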